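\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\def\C{\mathbb C}\def\R{\mathbb R}
\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cI{\mathcal I}\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\eps{\varepsilon}\def\hq{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Td}{Todd}
\DeclareMathOperator{\Supp}{Supp}\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}
\title{Moduli spaces of semistable sheaves on compact K\"ahler manifolds
and their K\"ahler metrics}
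\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By testing tautological classes against positive $dd^c$-closed currents, we show
that the moduli space of Gieseker--Maruyama-semistable torsion-free sheaves on a
compact K\"ahler manifold is K\"ahler on every relatively compact open subset.
The rank is arbitrary and properly semistable sheaves are allowed. For K\"ahler
surfaces and for projective manifolds with any K\"ahler polarisation, the moduli
space is a compact K\"ahler space.
\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$. A torsion-free
sheaf $E$ on $X$ is \emph{semistable} if $p_F(k)\le p_E(k)$ for $k\gg0$ and all
subsheaves $F\ne0$, where
\[ P_E(k)=\int_X\ch(E)\,e^{k\omega}\Td(X),\qquad p_E=P_E/\rk E .\]
If $[\omega]$ is integral, Geometric Invariant Theory yields a projective moduli
space. In general one asks, following Tyurin (see \cite{GT}), whether a moduli
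space exists. One also asks whether it is K\"ahler, which is the natural
substitute for projectivity.

For projective $X$, Greb, Ross and Toma \cite{GRT} obtained projective moduli
spaces for real ample classes on threefolds. Greb and Toma \cite{GT} proved that
in rank two there is a proper good moduli space for every K\"ahler class. The
criterion of \cite{AHLH} has since given proper good moduli spaces in higher
rank, see \cite{MPT}. These constructions by stacks provide no polarisation.

For non-projective $X$, the foundations are due to Toma \cite{To20,To21}, and
Zhou \cite{Zh} recently proved boundedness on surfaces. Polystable vector bundles
are treated in \cite{BuS}. Moduli spaces of slope-stable bundles carry the
Weil--Petersson metric \cite{Ko,ST}, which extends over degenerations as a
positive current \cite{BiS}. Its class is usually not K\"ahler on the whole
moduli space, as one sees already on Hilbert schemes of points. For smooth moduli
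spaces on K3 surfaces, the K\"ahler property is studied by hyperk\"ahler methods
in \cite{Pe,LS}. Our main result is part (2) of the following theorem.

\begin{thm*}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$, and let $\tau$
be a Chern character of positive rank.
\begin{enumerate}
\item The stack of semistable sheaves with Chern character $\tau$ has an analytic
good moduli space $M$. It is a Hausdorff complex space whose points are the
$S$-equivalence classes.
\item Every relatively compact open subset $U\subset M$ is a K\"ahler space. More
precisely, for the tautological classes $\lambda_j$ of
Section~\ref{s:classes}, the class
$\lambda_0+a_1\lambda_1+\dots+a_{n-1}\lambda_{n-1}$ is K\"ahler on $U$ if
$0\ll a_1\ll\dots\ll a_{n-1}$.
\item If the semistable sheaves with Chern character $\tau$ form a bounded set,
then $M$ is a compact K\"ahler space. This is the case if $X$ is projective or a
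surface.
\end{enumerate}
\end{thm*}

No coprimality or genericity assumption is made, and $M$ carries its natural,
possibly non-reduced structure. In the setting of \cite{GT}, the space $M$ is the
analytification of the algebraic space constructed there, which thus acquires a
K\"ahler metric. We do not prove boundedness on non-projective manifolds of
dimension at least three. Parts (1) and (2) do not depend on it.

By the duality of Sullivan and Harvey--Lawson \cite{Su,HL}, it suffices to prove
that $\sum_j(\lambda_j\cdot\nu)k^j>0$ for $k\gg0$ whenever $\nu\neq0$ is a
positive $dd^c$-closed current of bidimension $(1,1)$ with compact support in
$M$. For a curve $\nu$ this is an analogue of the Positivity Lemma of
Bayer--Macr\`\i\ \cite{BM}. The leading coefficient is the Weil--Petersson class.
We show that if it vanishes, then the sheaves parametrised by $\nu$ embed into
one fixed sheaf. A Harder--Narasimhan filtration with respect to $\nu$, taken on
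the \emph{parameter space}, then turns Gieseker semistability into positivity of
the remaining coefficients.

\subsection*{Structure of the paper}
Section~\ref{s:basic} lists the results we quote and introduces framed sheaves
and slices. The moduli space is constructed in Section~\ref{s:construction}.
Section~\ref{s:currents} treats tautological classes and currents, and
Section~\ref{s:positivity} contains the two positivity statements. The theorem is
deduced in Section~\ref{s:properties}.

\section{Basic notions and first properties}\label{s:basic}

\subsection{Global conventions}
As curves are classical, we assume $n\ge2$. We scale $\omega$ so that
$\int_X\omega^n=1$. Complex spaces are Hausdorff and may be non-reduced.
Manifolds are connected and second countable. A \emph{family} over $S$ is an
$S$-flat coherent sheaf on $X\times S$, and $q:X\times S\to S$ is the projection.
We call a proper map \emph{projective} if it has a relatively ample line bundle
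over each relatively compact open subset of the target. Polynomials are ordered
by their values at $k\gg0$. Smooth functions and K\"ahler metrics on complex
spaces are understood as in \cite{Va89}.

\subsection{Semistable sheaves}
Let $r$, $p$ and $\mu=c_1\cdot\omega^{n-1}/r$ be the rank, reduced Hilbert
polynomial and slope determined by $\tau$. Let $\cM$ be the stack of semistable
sheaves with Chern character $\tau$. The semistable sheaves with reduced
polynomial $p$, together with $0$, form an abelian category of finite length. In
Sections~\ref{s:basic} and~\ref{s:construction}, \emph{subobject} refers to this
category. We use the following results.
\begin{itemize}
\item[(A)] Coherent sheaves on $X$ have semi-universal deformations \cite{SiT},
and versality is open. For two families over $S$, the functor of homomorphisms is
represented by a linear space over $S$ \cite{Fl}.
\item[(B)] For a family over $S$, the relative Douady space of quotients with
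fixed Hilbert polynomial is proper over $S$. Over a compact subset of $S$, the
torsion-free quotients of the fibres with slope bounded above have finitely many
Hilbert polynomials. Semistability and $\mu$-stability are Zariski open
\cite{To21}.
\item[(C)] Let $S$ be a manifold, $\Sigma\subset S$ compact, and $\cE$ a coherent
sheaf on $X\times S$ with semistable general fibre. On some proper modification
of $S$ there is a family that is semistable over $\Sigma$ and agrees with $\cE$
wherever $\cE$ is flat with semistable fibres \cite[Thm.~4.1]{To20}.
\item[(D)] Let $F$ be reflexive and $\mu$-stable, with locally free locus
$X^\circ$. Let $\pi:\hat X\to X$ be a smooth projective modification, isomorphic
over $X^\circ$, such that $\hat F=\pi^*F/\mathrm{torsion}$ is locally free. Let
$\eta$ be a K\"ahler form on $\hat X$. Then every sequence $\eps\to0$ has a
subsequence along which the suitably scaled Hermite--Einstein metrics of $\hat F$
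for $\pi^*\omega+\eps\eta$ converge in $C^\infty_{\rm loc}(X^\circ)$ to a
Hermitian metric; see \cite[\S5]{LZZ} and \cite[proof of Thm.~1.2]{CGN}.
\end{itemize}

\begin{lemma}\label{l:rank}
Let $I$ be $\mu$-semistable of slope $\mu$, with a $\mu$-Jordan--H\"older
filtration whose factors are locally free at $x\in X$.
\begin{enumerate}
\item Every saturated subsheaf $N\subset I$ of slope $\mu$ is a subbundle near
$x$, and it is determined by its fibre $N(x)\subset I(x)$.
\item There are a reflexive sheaf $J$, locally free at $x$, and a map
$\xi:J\to\C_x$ with the following property. The map
$\xi_*:\Hom(F,J)\to\Hom(F,\C_x)$ is injective if $F$ is reflexive and
$\mu$-stable of slope $\mu$. It is surjective if $F\subset I$ has slope $\mu$ and
is locally free at $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We use induction on the length. Let $I_1$ be the first step of the
filtration. By stability, either $I_1\subset N$ or $N\cap I_1=0$. In the first
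case we pass to $I/I_1$. In the second, $N$ agrees with its saturation in $I/I_1$
in codimension one. Both are reflexive near $x$, so they agree there, and
induction applies.

It follows that $N$ and $I/N$ satisfy the hypothesis imposed on $I$. A non-zero
map between two such sheaves induces a non-zero map between two factors. This is
an isomorphism in codimension one, hence at $x$. So if $N(x)=N'(x)$, the map
$N\to I/N'$ vanishes, and $N=N'$ by symmetry.

(2) Let $\xi:I'=I\otimes I(x)^*\to\C_x$ be the trace. Let $N\subset\ker\xi$ have
maximal rank among the saturated subsheaves of $I'$ that are zero or of slope
$\mu$. Put $J=(I'/N)^{**}$, which is locally free at $x$ by (1). A non-zero map
$F\to J$, with $F$ reflexive and $\mu$-stable of slope $\mu$, has saturated image
of slope $\mu$. By maximality of $N$, this image is not killed by $\xi$. If
$F\subset I$ has slope $\mu$ and is locally free at $x$, it is saturated near
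$x$, so $F(x)\subset I(x)$ by (1). A linear form on $F(x)$ extends to some
$l\in I(x)^*$, and is then the image of $a\mapsto a\otimes l$ under $\xi_*$.
\end{proof}

\subsection{Framed sheaves and slices}
Fix $x\in X$. A \emph{framed sheaf} is a semistable sheaf $E$ of rank $r$ with
$p_E=p$, together with a map $e:E\to\C_x^r$ that kills no non-zero subobject.
This notion is dual to the pairs of Joyce--Song \cite{JS}.

\begin{lemma}
Framed sheaves have a fine moduli space $R$.
\end{lemma}
\begin{proof}
The condition on $e$ is open by (B), so by (A) the stack of framed sheaves has a
smooth atlas. For two framed families $(\cE,e)$ and $(\cE',e')$, consider the map
of linear spaces $g\mapsto e'g$. It is injective on fibres, because the image of
$g$ is a subobject. Hence it is a closed embedding. If $e'g=e$, then $g$ is
fibrewise injective, hence bijective. Thus the diagonal of the stack is a closed
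embedding. Transversal slices to the orbits in the atlas are therefore \'etale
charts. They are injective after shrinking, and they glue to a Hausdorff space.
\end{proof}

Let $R^\circ\subset R$ be the open set where $E$ is locally free at $x$ and
$e(x)$ is bijective. Then $[R^\circ/\GL_r]$ is open in the stack of sheaves. It
contains all polystable sheaves of rank $r$ and reduced polynomial $p$ that are
locally free at $x$. The stabiliser of $z\in R^\circ$ is $\Aut(E_z)$. It is
connected, being the unit group of an algebra.

Let $V$ be a module over a connected reductive group $G$ with maximal compact
subgroup $K$, and let $B\subset V$ be a $K$-invariant ball about $0$. The
functions $t\mapsto|\exp(it\zeta)v|^2$, $\zeta\in\operatorname{Lie}K$, are
convex. So $\{g\mid gv\in B\}$ is connected for $v\in B$. This gives the
\emph{continuation principle}: closed subspaces of $B$, and maps or sections on
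them, that are equivariant for $K$ and for the local $G$-action extend
$G$-equivariantly over $GB$. The set $GB$ is saturated for $V\to V\hq G$, and the
images of these sets form a neighbourhood basis of the image of $0$. Closed
invariant subspaces $S\subset GB$ have analytic Hilbert quotients $S\hq G$. See
\cite{He,HH}.

\begin{lemma}[Slices]\label{l:slice}
Let $z\in R^\circ$ have polystable sheaf, and put $G=\Aut(E_z)$. There are $V$
and $S\subset GB$ as above, and an equivariant map $(S,0)\to(R^\circ,z)$, such
that $\GL_r\times_GS\to R^\circ$ is locally biholomorphic and preserves
stabilisers.
\end{lemma}
\begin{proof}
Embed a neighbourhood of $z$ into $T_zR$, equivariantly for $K$. Intersect it
with a small ball $B$ in an invariant complement $V$ to the tangent space of the
orbit, and call the result $S_0$. Let $\mathfrak n$ be an invariant complement to
$\operatorname{Lie}G$ in $\mathfrak{gl}_r$. By the implicit function theorem,
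$\exp(\mathfrak n)\times S_0\to R^\circ$ is an isomorphism near $(1,0)$. Now
apply the continuation principle and put $S=GS_0$. Corresponding stabilisers have
the same dimension and the larger one is connected, so they agree, as in
\cite{GT}.
\end{proof}

\begin{lemma}\label{l:double}
Let $z,z'\in R^\circ$ have polystable sheaves, and suppose that $y_i\to z$ and
$y_i'=h_iy_i\to z'$ with $h_i\in\GL_r$. Then $E_z\cong E_{z'}$. If $z=z'$ and
$\Omega$ is a neighbourhood of $z$, then for large $i$ there is a path $h(t)$
from $1$ to $h_i$ with $h(t)y_i\in\Omega$.
\end{lemma}
\begin{proof}
Direct sum identifies $R^\circ\times R^\circ$ with the fixed locus of the
block-scalar torus in the corresponding space of rank $2r$. Take a slice at
$(z,z')$. Choose its compact group to contain $K\times K'$, and also the block
transposition $\iota$ if $z=z'$. Write $(y_i,y_i')=u_iw_i$ with $u_i\to1$ in
$\exp(\mathfrak n)$ and $w_i\to0$ in the slice. By uniqueness of this
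decomposition, $u_i$ is block diagonal. After moving $y_i$ and $y_i'$ along short
paths, we may assume $u_i=1$.

The matrix $m_i=\left(\begin{smallmatrix}0&h_i^{-1}\\h_i&0\end{smallmatrix}\right)$
fixes $(y_i,y_i')$. By Lemma~\ref{l:slice}, it lies in $\Aut(E_z\oplus E_{z'})$
and fixes $w_i$. Its blocks give $E_z\cong E_{z'}$. If $z=z'$, then
$\iota m_i=(h_i,h_i^{-1})\in G\times G$ sends $w_i$ to $\iota w_i$, which has the
same norm. By convexity, it is joined to $1$ by a path $g(t)$ in $G\times G$ with
$|g(t)w_i|\le|w_i|$. Take the first component of this path.
\end{proof}

\section{Construction of the moduli space}\label{s:construction}

An \emph{analytic good moduli space} is a morphism $\cM\to M$ that locally on $M$
has the form $[S/G]\to S\hq G$. Such a morphism is universal for maps to complex
spaces.

\begin{thm}[Existence]\label{t:existence}
The stack $\cM$ has an analytic good moduli space $M$, whose points are the
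$S$-equivalence classes.
\end{thm}
\begin{proof}
\emph{Step 1: for small $B$, the map $[S/G]\to\cM$ is an open embedding.}
Otherwise there are $s_i,s_i'\to0$ and $h_i$ such that $[h_i,s_i]\ne[1,s_i']$ in
$\GL_r\times_GS$, while $h_is_i=s_i'$ in $R^\circ$. Let $\sigma$ be the local
inverse near $z$, and let $h(t)$ be the path from Lemma~\ref{l:double}. Then
$[h(t),s_i]$ and $\sigma(h(t)s_i)$ lift the same path and start at the same
point. So their endpoints agree, a contradiction.

\emph{Step 2: saturation.} By (B), the space of subobjects $E'\subset E_s$ is
proper over $S$. Over $s=0$ we have $E'\oplus E_0/E'\cong E_0$. Hence
$E'\oplus E_s/E'$ lies in $[S/G]$ for all small $s$ and all $E'$. It is a
degeneration of $E_s$, so it is represented by a point of $\overline{Gs}$. After
shrinking $B$ and iterating, we find that the polystable sheaf
$\operatorname{gr}(E_s)$ is represented in $\overline{Gs}$ for every $s\in S$.

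In particular, closed orbits are polystable. By Lemma~\ref{l:double}, a
polystable orbit has no other polystable orbit in its closure. Thus the fibres of
$S\to S\hq G$ are the $S$-equivalence classes. Every semistable sheaf degenerates
to its graded object, so the open substack $[S/G]$ is a union of such classes.

\emph{Step 3: gluing.} The intersection of two such substacks is open and
saturated in both. Hence the spaces $S\hq G$, with their sheaves of invariant
functions, glue. Suppose that the points given by two polystable sheaves cannot
be separated. Choose $x$ where both are locally free. Shrinking the two balls
produces sequences as in Lemma~\ref{l:double}, so the sheaves are isomorphic.
Thus $M$ is Hausdorff.
\end{proof}

The next result replaces the missing universal family on $M$.

\begin{prop}\label{p:cover}
Let $R_\tau\subset R$ be the locus with Chern character $\tau$. For every
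$x\in X$, the map $R_\tau\to M$ is projective and surjective.
\end{prop}
\begin{proof}
A polystable sheaf has at most $r$ stable summands, and each has a non-zero map
to $\C_x$. The direct sum of these maps is a framing, which proves surjectivity.

Consider a small chart $[S/G]$, built from a base point $x'$. The linear space of
all maps $e:E_s\to\C_x^r$ embeds equivariantly into $S\times W$, where $W$ is a
$G$-module on which the homotheties have weight $-1$. They act trivially on $V$,
so $(V\times W)\hq G=V\hq G$.

By the Rees construction and saturation, one-parameter subgroups $\rho$ for which
$\lim_{t\to0}\rho(t)s$ exists correspond to filtrations of $E_s$ by subobjects
$E^{\ge j}$. The limit of $e$ exists exactly when $e(E^{\ge1})=0$. For the
character $\det$ of $G\subset\GL_r$ we have
$\langle\det,\rho\rangle=\sum_jj\rk(E^{\ge j}/E^{\ge j+1})$. If $e$ is a framing,
this number is negative for every non-trivial $\rho$ under which $(s,e)$ has a
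limit. If $e$ kills a non-zero subobject, the filtration with weights $1,0$ makes
it positive. By King's criterion \cite{Ki}, the framings are exactly the
$\det^{-1}$-semistable points, and all of them are stable.

So $R_\tau$ is projective over $S\hq G$. The relatively ample bundle is the
restriction of $(\det\cE)^{\pm1}$ to $\{x'\}\times R_\tau$, where $\cE$ is the
universal family and the sign is the same in all charts. Its Chern class does not
depend on $x'$, so one choice is ample on all fibres.
\end{proof}

\section{Tautological classes and harmonic currents}\label{s:currents}

\subsection{Tautological classes}\label{s:classes}
Consider the Deligne complexes $\R(j)_D=[\R(j)\to\cO\to\dots\to\Omega^{j-1}]$ on
the site of complex spaces. Gillet's construction \cite{Gi} extends the universal
classes on $B_\bullet\GL_N$ to sheafified $K$-theory. It gives Chern characters
$\ch_j\in H^{2j}(\R(j)_D)$, also with supports, for perfect complexes on complex
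spaces and analytic stacks. They are additive, multiplicative and compatible with
pull-back. On a manifold, $H^{2j}(\R(j)_D)$ is real Bott--Chern cohomology, and
for vector bundles one obtains the classes of the Chern--Weil forms. We need two
further properties.
\begin{itemize}
\item[(E)] On a manifold, classes in $H^{2j}(\R(j)_D)$ that agree outside an
analytic set of codimension $>j$ are equal. If $\Supp\cQ$ has codimension
$\ge j$, then $\ch_j(\cQ)$ is the class of the codimension $j$ cycle of $\cQ$.
\item[(F)] The Grothendieck--Riemann--Roch formula holds for maps of compact
manifolds.
\end{itemize}
For (E), note that by Scheja's theorem the cohomology of $\R(j)_D$ with supports
in codimension $c\ge j$ vanishes in degrees $<j+c$. This gives the first claim.
It also reduces the second to a local statement at general points of the support,
where $\cQ$ is an iterated extension of Koszul complexes. For (F), deformation to
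the normal cone gives the formula for embeddings. By Grivaux's uniqueness theorem
\cite{Gr}, our classes then agree with those of \cite{BSW}, where the general
formula is proved.

Let $\cP_S=\cO_S/i\R$ be the sheaf of pluriharmonic functions. K\"ahler classes
live in $H^1(S,\cP_S)$. A class $u\in H^{n-j+1,n-j+1}(X,\R)$ pairs to zero with
$F^jH^{2j-2}(X)$. Passing to forms relative to $S$ and integrating against $u$
therefore defines a morphism $Rq_*\R(j)_D\to\R(1)_D[2-2j]$. Applying it to
$\ch_j(\cE)$ and extending linearly, we get functorial classes
\[ \langle\cE,u\rangle\in H^1(S,\cP_S),\qquad
u\in\textstyle\bigoplus_iH^{i,i}(X,\R),\]
for perfect complexes $\cE$ on $X\times S$, in particular for families. If $S$ is
a manifold, this is the $(1,1)$-part of $q_*(\ch(\cE)u)$. Write
\[ p(k)\,\omega^n-e^{k\omega}\Td(X)=\sum_{j=0}^{n-1}u_jk^j .\]

\begin{lemma}
For the universal family $\cE$ on $\cM$, the class $\langle\cE,u_j\rangle$ is the
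pull-back of a class $\lambda_j\in H^1(M,\cP_M)$.
\end{lemma}
\begin{proof}
On a chart, the class is a $G$-equivariant $\cP_S$-torsor. Its restriction to
$[0/G]$ is trivial, because $\int_X\ch(F)u_j=0$ for each stable summand $F$ of
$E_0$. Take a section $\sigma$ near $0$ and average it over $K$. Locally near
$K\times\{0\}$, write $g^*\sigma-\sigma=\operatorname{Re}f(g,s)$ with $f$
holomorphic. For $g\in K$ the function $f(g,\cdot)$ is constant. By the identity
theorem, $f(g,s)=f(g,0)$, and this has real part zero. So $\sigma$ is locally
$G$-invariant, and it continues to an invariant section over a smaller chart.

Averaging and continuation also show that an invariant section of $\cP_S$ is,
over a smaller chart, the real part of an invariant holomorphic function. Hence
the direct image of our torsor is a $\cP_M$-torsor, as required.
\end{proof}

\subsection{Harmonic currents}
Let $S$ be a second countable complex space. A \emph{form} on $S$ is a continuous
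function on the Zariski tangent space that is a Hermitian form on each fibre.
Examples are the Levi forms $dd^c\varphi$ of smooth functions. Fix a positive
definite form $\gamma$. A \emph{harmonic current} is a functional $\nu$ on forms
that kills all $dd^c\varphi$ and is given by a finite positive measure with
compact support on the unit tangent vectors. Expressions such as ``$\nu$-almost
every'' refer to such a measure or to its image in $S$.

Harmonic currents can be pushed forward. Those of mass one over a given compact
set form a compact metrisable convex set. By Choquet's theorem, every harmonic
current is therefore an integral of \emph{extremal} ones.

A class $\alpha\in H^1(S,\cP_S)$ is given by a cocycle $\varphi_a-\varphi_b$ with
smooth $\varphi_a$. The $dd^c\varphi_a$ glue to a form $\theta$, and we put
$\alpha\cdot\nu=\nu(\theta)$. The following is the argument of \cite{Su,HL}.

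\begin{lemma}\label{l:HB}
Let $\Sigma\subset S$ be compact. If $\alpha\cdot\nu>0$ for every harmonic
current $\nu\ne0$ supported over $\Sigma$, then $\alpha$ is K\"ahler near
$\Sigma$.
\end{lemma}
\begin{proof}
Work in the space of continuous functions on the unit vectors over $\Sigma$. If
the affine space $\{\theta+dd^c\varphi\}$ missed the open cone of positive
functions, Hahn--Banach would give a harmonic $\nu\ne0$ with $\nu(\theta)\le0$.
So some $\theta+dd^c\varphi$ is positive over $\Sigma$. Its potentials are
strictly plurisubharmonic in minimal local embeddings.
\end{proof}

The first part of the next lemma is a version of the cut-off theorem \cite{Ba}.

\begin{lemma}\label{l:cut}
Let $A\subset S$ be analytic. Let $\nu$ be a finite positive measure on the unit
vectors of $S\setminus A$, lying over a compact subset of $S$. Assume that
$\nu(dd^c\varphi)=0$ whenever $\varphi$ vanishes near $A$.
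\begin{enumerate}
\item $\nu$ is a harmonic current on $S$.
\item Let $\theta$ be a form on $S$. Let $u$ be smooth on $S\setminus A$ and
locally bounded above on $S$, with $\theta+dd^cu\ge0$ on $S\setminus A$. Then
$0\le\nu(\theta+dd^cu)\le\nu(\theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Near the compact set, choose $\psi\le0$ that is smooth off $A$, tends to
$-\infty$ at $A$, and satisfies $dd^c\psi\ge-C\gamma$. It is obtained by patching
local generators of the ideal of $A$ as in \cite[Lem.~3.5]{Dem}. Let $\chi$ be
smooth and convex, with $\chi=0$ on $(-\infty,0]$ and $\chi'=1$ on $[1,\infty)$.

(1) Testing with $\chi(\psi+k)$ gives
\[ \nu\big(\chi'(\psi+k)(dd^c\psi+C\gamma)+\chi''(\psi+k)\,d\psi\wedge d^c\psi\big)
\le C\nu(\gamma).\]
Hence $dd^c\psi$ is $\nu$-integrable. Integrating in $k$, we also get
$\int_{\psi>-k}d\psi\wedge d^c\psi\,d\nu=O(k)$. Put $\rho_k=\rho(\psi/k)$, where
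$\rho=1$ near $0$ and $\rho=0$ on $(-\infty,-1]$. Then $dd^c\rho_k$ and
$d\rho_k\wedge d^c\rho_k$ tend to $0$ in $L^1(\nu)$. Therefore
$\nu(dd^c\varphi)=\lim\nu(dd^c(\rho_k\varphi))=0$ for every smooth $\varphi$.

(2) Testing with $\chi(u+\delta\psi+k)$, where $\delta>0$, gives
$\nu\big(\chi'(u+\delta\psi+k)(dd^cu-C\delta\gamma)\big)\le0$. Let $k\to\infty$,
and then $\delta\to0$.
\end{proof}

By (1), an extremal current $\nu\ne0$ is either carried by a given analytic set
or gives it no mass. So $\nu$ is carried by an irreducible reduced $Y\subset S$
whose proper analytic subsets have no mass. Test with $\sum\rho_a|g_a|^2$, where
the $g_a$ are local systems of equations of $Y$ and $(\rho_a)$ is a partition of
unity. This shows that $\nu$-almost every vector is tangent to $Y$. Thus $\nu$ is
an extremal current on $Y$ that charges no proper analytic subset. We say that
$\nu$ is \emph{generic} on $Y$.

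\begin{lemma}[Lifting]\label{l:lift}
Let $\nu$ be generic on $Y$. Let $f:Y'\to Y$ be projective and surjective with
$Y'$ irreducible, and let $A'\subsetneq Y'$ be analytic. Then there are a manifold
$T$, a proper map $T\to Y'$ with image not contained in $A'$, and a generic
current on $T$ that maps to $\nu$.
\end{lemma}
\begin{proof}
All estimates are made over a relatively compact neighbourhood of $\Supp\nu$.
First let $f$ be a resolution by blow-ups. Off the exceptional divisor, some
Hermitian metric on $Y'$ has the form $Cf^*\gamma+dd^c\psi$ with $\psi$ bounded
above. By Lemma~\ref{l:cut}, the measure $\nu$, regarded on the isomorphism
locus, has finite mass on $Y'$ and is harmonic there. It is clearly generic.

We may thus assume that $Y$ and $Y'$ are manifolds. Let $e$ be the relative
dimension. Choose a closed $(1,1)$-form $\eta$ with $\tilde\eta=\eta+f^*\gamma>0$.
Over the Zariski open set $Y^\circ$ where $f$ is a submersion, define a positive
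current by
\[ \nu'(\alpha)=\nu\big(f_*(\alpha\wedge\tilde\eta^e)\big).\]
It maps to a positive multiple of $\nu$ and gives no mass to $A'$. We have
$0\le f_*\tilde\eta^{e+1}=f_*\eta^{e+1}+c\gamma$ for a constant $c$. So the closed
current $f_*\eta^{e+1}$ equals $\theta+dd^cu$ with $\theta$ smooth and $u$
quasi-plurisubharmonic. By Lemma~\ref{l:cut}(2), the mass $\nu'(\tilde\eta)$ is
finite. Moreover $f_*(dd^c\varphi\wedge\tilde\eta^e)=dd^cf_*(\varphi\eta^e)$ on
$Y^\circ$, so $\nu'$ is harmonic by Lemma~\ref{l:cut}(1).

Decompose $\nu'$ into extremal currents. Almost all of them give no mass to $A'$
and, as $\nu$ is extremal, map to multiples of $\nu$. Choose one with non-zero
image, rescale it, and resolve the subspace on which it is generic.
\end{proof}

\begin{lemma}[Ergodicity]\label{l:erg}
Let $\nu$ be generic on a manifold $T$ of dimension $m$.
\begin{enumerate}
\item Let $w$ be a bounded smooth real function on a dense Zariski open subset.
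If $\partial w$ and $dd^cw$ vanish on $\nu$-almost every vector, then $w$ is
constant almost everywhere.
\item Let $Z\subset X\times T$ be irreducible of dimension $m+d$, $d\ge-1$. Then
$q_*([Z]\,\omega^{d+1})\cdot\nu\ge0$. If equality holds and $q(Z)=T$, then
$Z=A\times T$ for some $A\subset X$. Here $X$ may be any compact K\"ahler
manifold.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Assume $0\le w\le1$. If $\varphi$ vanishes near the complement of the open
set, then $\nu(w\,dd^c\varphi)=\nu(dd^c(w\varphi))=0$. By Lemma~\ref{l:cut}(1),
$w\nu$ is harmonic. By extremality it is a multiple of $\nu$.

(2) The current $\beta=q_*([Z]\wedge\omega^{d+1})$ is closed and positive. It is
smooth on a dense Zariski open set $T^\circ$ over which a resolution of $Z$ is
submersive or empty. By Lemma~\ref{l:cut}(2), the number in question is at least
$\nu(\beta|_{T^\circ})\ge0$.

Suppose that it vanishes and that $q(Z)=T$. For $v$ tangent at a general point
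$t$, the value $\beta(v)$ is a positive multiple of the squared $L^2$-norm of the
normal variation of $Z_t$. So for almost every $v$, the vector $(0,v)$ is tangent
to $Z$ at the general points of $Z_t$. Hence (1) applies to
$w(t)=\int_{Z_t}\sigma$, for every smooth real $(d,d)$-form $\sigma$ on $X$. These
functions are bounded because the volume of $Z_t$ is constant. Using a countable
dense set of $\sigma$, we find that $Z_t$ is almost everywhere equal to a fixed
$A$. The analytic set $\{t\mid A\times\{t\}\subset Z\}$ has full mass, so it is
$T$.
\end{proof}

\section{Positivity of the tautological classes}\label{s:positivity}

In this section $\nu$ is generic on a manifold $T$ of dimension $m$, and $\cE$ is
a family of semistable sheaves with Chern character $\tau$ over $T$. For a sheaf
$V$ on $T$ put $\deg V=c_1(V)\cdot\nu$. Effective divisors have non-negative
degree by Lemma~\ref{l:cut}(2). For a coherent sheaf $\cQ$ on $X\times T$, let
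$P(\cQ)$ be the Hilbert polynomial of its general fibre, and put
\[ \Lambda(\cQ)=\langle\cQ,e^{k\omega}\Td(X)\rangle\cdot\nu,\qquad
b(\cQ)=\langle\cQ,\mu\omega^n-\omega^{n-1}\rangle\cdot\nu .\]
Let $\deg\cE=\langle\cE,\omega^n\rangle\cdot\nu$. By the $dd^c$-lemma on $X$, this
is the degree of $\det\cE$ on any $\{x\}\times T$. By definition,
\begin{equation}\label{e:ell}
\ell(\nu):=\sum_j(\lambda_j\cdot\nu)k^j=\deg(\cE)\,p-\Lambda(\cE),\qquad
(n-1)!\,\lambda_{n-1}\cdot\nu=b(\cE).
\end{equation}

\subsection{The leading coefficient}
We begin with the fibre integral formula for the Weil--Petersson form, compare
\cite{ST,BiS}, applied on a resolution.

\begin{lemma}\label{l:WP}
Let $\cG$ be a family over $T$ whose general fibre is torsion-free and
$\mu$-stable of slope $\mu$. Put $\cH=\cG^{**}$. Then $b(\cH)\ge0$. If equality
holds, the isomorphism class of $\cG_t^{**}$ is constant almost everywhere.
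\end{lemma}
\begin{proof}
The singular locus of $\cH$ has codimension at least three. Choose a smooth
projective modification $\pi:W\to X\times T$, isomorphic off this locus, such
that $\hat\cH=\pi^*\cH/\mathrm{torsion}$ is locally free. Put $f=q\pi$. Over a
dense Zariski open set $T^\circ$, the map $f$ is a submersion, $W_t$ is a
modification of $X$, the sheaf $\cH$ is flat, and $\cH_t=\cG_t^{**}$ is
$\mu$-stable. Over a relatively compact neighbourhood of $\Supp\nu$, choose a
closed $(1,1)$-form $\eta$ on $W$ with $\eta+f^*\gamma>0$. Put
$\omega_\eps=\pi^*\omega+\eps\eta$.

\emph{Step 1: curvature.} By (B), subsheaves of $\cH_t$ of smaller rank have
slope at most $\mu-\delta$, with $\delta>0$ independent of $t$. By the
Chern--Weil formula, the numbers $c_1(N)\cdot\pi^*\omega^i\eta^{n-1-i}$ for
$N\subset\hat\cH_t$ are uniformly bounded above. So for small $\eps$, all
$\hat\cH_t$ with $t\in T^\circ$ are $\mu$-stable for $\omega_\eps$. By \cite{UY}
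and the implicit function theorem, their normalised Hermite--Einstein metrics
form a smooth metric $h_\eps$ over $T^\circ$. Write $\Theta=\frac i{2\pi}F_{h_\eps}$,
so that $\Theta\wedge\omega_\eps^{n-1}=\kappa_\eps\omega_\eps^n\,\mathrm{Id}$ on
the fibres. For a metric $h$ put
\[ \beta_\eps(h)=f_*\big(\kappa_\eps c_1(h)\wedge\omega_\eps^n
-\ch_2(h)\wedge\omega_\eps^{n-1}\big).\]
Let $v$ be tangent at $t\in T^\circ$. Let $\tilde v$ be its lift that is
$\omega_\eps$-orthogonal to $W_t$, and put $a_\eps(v)=\iota_{\tilde v}\Theta|_{W_t}$.
Expand the integrand into horizontal, mixed and vertical parts. The terms
containing the horizontal part of $\Theta$ cancel by the Hermite--Einstein
equation. What remains is
\[ \beta_\eps(h_\eps)(v)=c\|a_\eps(v)\|_{L^2}^2+\int_{W_t}\omega_\eps(\tilde v)
\Big(\tfrac{n+1}2\rk(\cH)\kappa_\eps^2\,\omega_\eps^n
-\tfrac{n-1}2\tr(\Theta_0^2)\wedge\omega_\eps^{n-2}\Big).\]
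Here $c>0$ depends only on $n$, and $\Theta_0$ is the primitive part of
$\Theta|_{W_t}$. The bracket is a non-negative volume form. Its integral is
cohomological and bounded in $\eps$. Since $\omega_\eps(\tilde v)\ge-\eps\gamma(v)$,
we obtain
\begin{equation}\label{e:WP}
\beta_\eps(h_\eps)+C\eps\gamma\ge c\|a_\eps\|^2 .
\end{equation}

\emph{Step 2: potentials.} Fix a smooth metric $h_0$ on $\hat\cH$. Write
$\beta_\eps(h_0)=\theta_\eps+dd^cu_\eps$ as currents, with $\theta_\eps$ smooth.
On $T^\circ$ we have $\beta_\eps(h_\eps)=\beta_\eps(h_0)+dd^cD_\eps$, where
$D_\eps$ is a positive multiple of the fibrewise Donaldson functional of $h_\eps$
relative to $h_0$. Hermite--Einstein metrics minimise this functional
\cite[Ch.~VI]{Ko}, so $D_\eps\le0$.

Locally over $T$ there is a K\"ahler form $\Omega$ on $W$, and
$\pm\beta_\eps(h_0)\le Cf_*\Omega^{n+1}$. The current $f_*\Omega^{n+1}$ has
continuous potentials wherever $f$ is equidimensional \cite{Va84}, hence outside
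a set of codimension two. So $u_\eps$ is locally bounded there. By \eqref{e:WP}
and the extension theorems for plurisubharmonic functions, $u_\eps+D_\eps$ is
locally bounded above everywhere. Lemma~\ref{l:cut}(2) now gives
\[ c\int\|a_\eps\|^2d\nu\le\nu(\theta_\eps)+C\eps\,\nu(\gamma).\]
By (E) we have $\pi_*\ch_j(\hat\cH)=\ch_j(\cH)$ for $j\le2$. So the right-hand
side tends to $b(\cH)$, and $b(\cH)\ge0$.

\emph{Step 3: equality.} Suppose $b(\cH)=0$. Along some sequence $\eps\to0$ we
have $\|a_\eps(v)\|\to0$ for almost every $v$. Fix such a vector at
$t\in T^\circ$, and let $X^\circ$ be the locally free locus of $\cH_t$. On
$X^\circ$ we have $\tilde v\to(0,v)$. Up to a constant, $\iota_{(0,v)}\Theta$
represents the Kodaira--Spencer class of $v$ in
$H^1(X^\circ,\mathcal End\,\cH_t)$. By (D), this class therefore has
representatives tending to zero in $L^2_{\rm loc}$.

As $X\setminus X^\circ$ has codimension at least three, this cohomology group is
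$\Ext^1_X((\mathcal End\,\cH_t)^*,\cO_X)$. It is finite-dimensional, so
$\bar\partial$ has closed range, and the class vanishes. A splitting over
$X^\circ$ of a self-extension of $\cH_t$ extends to $X$ by reflexivity. Thus the
first-order deformation of $\cH_t$ in the direction $v$ is trivial.

Let $g:T^\circ\to M'$ be the map to the moduli space that
Theorem~\ref{t:existence} provides for the sheaves $\cH_t$. We have shown that
$dg(v)=0$ for almost every $v$. Apply Lemma~\ref{l:erg}(1) to $\varphi\circ g$,
for bump functions $\varphi$ on $M'$.
\end{proof}

\begin{prop}\label{p:leading}
We have $b(\cE)\ge0$. If equality holds, then after replacing $(T,\nu)$ by a lift
as in Lemma~\ref{l:lift}, the following statements hold.
\begin{enumerate}
\item $\cE$ has a filtration with $T$-flat torsion-free factors $\cG_j$, and
there are $\mu$-stable reflexive sheaves $F_j$ of slope $\mu$ with
$\cG_{j,t}^{**}\cong F_j$ for all $t$.
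\item There is a $\mu$-semistable sheaf $I$ of slope $\mu$ into which $\cE_t$
embeds for all $t$ in a non-empty open set.
\end{enumerate}
\end{prop}
\begin{proof}
By (B) and Baire's theorem, some irreducible component $Q$ of a relative flag
space of $\cE$ is proper and surjective over $T$ and generically parametrises
$\mu$-Jordan--H\"older filtrations. For suitable $x$, Lemma~\ref{l:rank}(1) shows
that $Q$ is bimeromorphic to a subspace of the flag space of
$\cE|_{\{x\}\times T}$. By Hironaka's Chow lemma \cite{Hi}, a modification of $Q$
is projective over $T$. By Lemma~\ref{l:lift}, we may thus assume that $\cE$ has
a filtration with flat factors $\cG_j$ whose general fibres are torsion-free and
$\mu$-stable of slope $\mu$. The $\cG_j$ are then torsion-free.

Let $Z_j$ be the codimension two cycle of $\cG_j^{**}/\cG_j$. By (E),
\[ b(\cE)=\sum_jb(\cG_j^{**})+\sum_jq_*([Z_j]\,\omega^{n-1})\cdot\nu .\]
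All terms are non-negative by Lemmas~\ref{l:WP} and~\ref{l:erg}(2). Assume from
now on that they all vanish.

(1) We have $\cG_{j,t}^{**}\cong F_j$ for almost every $t$. By semicontinuity and
genericity, $\Hom(\cG_{j,t},F_j)\ne0$ for all $t$. Each $\cG_{j,t}$ is
$\mu$-semistable up to torsion in codimension two, because $\cE_t$ is
$\mu$-semistable. So a non-zero map to $F_j$ is an isomorphism in codimension
one.

(2) The components of the $Z_j$ that dominate $T$ are products. Hence there is an
analytic set $A\subset X$ of codimension at least two such that, for general $t$,
the sheaves $F_j/\cG_{j,t}$ are supported in codimension at least three outside
$A$. We claim that each step $E_j$ of the filtration of such an $\cE_t$ embeds
into a member of a countable set of reflexive $\mu$-semistable sheaves of slope
$\mu$.

Suppose inductively that $E_{j-1}\subset I'$. Pushing out gives
$0\to I'\to E'\to\cG_{j,t}\to0$ with $E_j\subset E'$. Enlarge $A$ by the singular
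loci of $I'$ and $F_j$. Outside $A$ the extension splits locally, since there
$\mathcal Ext^1(\cG_{j,t},I')=\mathcal Ext^2(F_j/\cG_{j,t},I')=0$. So the image of
$E'^{**}\to F_j$ contains $F'=\cI_A^NF_j$ for some $N$. Thus $E'^{**}$ is the
reflexive hull of an extension of $F'$ by $I'$. Every such extension embeds into
$U\oplus F'$, where $U$ is the universal extension of $F'\otimes\Ext^1(F',I')$ by
$I'$. The sheaf $(U\oplus F')^{**}$ depends only on $j$, $I'$ and $N$. This
proves the claim.

Finally, choose $t$ general and such that $\dim\Hom(\cE_t,I)$ takes its generic
value for every $I$ in the countable set. An embedding $\cE_t\subset I$ then
extends to nearby fibres.
\end{proof}

\subsection{Subsheaves of exterior products}
From now on $T$ is compact. Slopes and stability of sheaves on $T$ refer to
$\deg$. The degrees of the subsheaves $N$ of a vector bundle $V$ are bounded
above: apply Lemma~\ref{l:cut}(2) to the logarithm of the norm of
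$\det N\to\bigwedge^{\rk N}V$. So Harder--Narasimhan filtrations exist, by the
same argument as for movable classes \cite{GKP}.

Call a proper analytic subset of $T$ \emph{negligible} if all its divisorial
components have degree zero. Fix $s\in\R$. Modulo sheaves with negligible
support, the semistable sheaves of slope $s$ form an abelian category $\cC$ of
finite length. Its simple objects are the stable sheaves.

\begin{lemma}\label{l:frame}
Simple objects of $\cC$ have endomorphism ring $\C$. For $V\in\cC$ and
$t_0\in T$, there is a meromorphic frame of $V$ on a ball about $t_0$ in which
all subobjects of all $V^{\oplus e}$ are generically constant subspaces.
\end{lemma}
\begin{proof}
A meromorphic function with negligible polar set is constant, by
Lemma~\ref{l:erg}(2) applied to its graph in $\mathbb P^1\times T$. So
endomorphisms in $\cC$ have constant characteristic polynomials. This gives the
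first claim, and shows that $\cC$ has finite-dimensional $\Hom$-spaces.

By Gabber's lemma \cite[2.14]{De}, the subquotients of the $V^{\oplus e}$ then
form the category of finite modules over a finite-dimensional $\C$-algebra
$\mathsf A$. Let $\mathsf K$ be the fraction field of $\cO_{T,t_0}$. The exact
functor $N\mapsto N_{t_0}\otimes\mathsf K$ is given by tensoring with a
projective $\mathsf A\otimes\mathsf K$-module. As $\C$ is algebraically closed,
this module is defined over $\C$. So the functor is isomorphic to
$\Phi\otimes\mathsf K$ for an exact functor $\Phi$ to complex vector spaces. A
basis of $\Phi(V)$ is the required frame.
\end{proof}

Put $\Lambda_s=\Lambda-sP$. This function is additive, and
$\Lambda_s(F\boxtimes V)=0$ if $V$ has slope $s$. Call a sheaf $\cQ$ on
$X\times T$ \emph{vertical} if $q(\Supp\cQ)\ne T$.

\begin{lemma}\label{l:RR}
Let $\cQ$ be a coherent sheaf on $X\times T$.
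\begin{enumerate}
\item If $\dim\Supp\cQ\le m+d$, then $\Lambda_s(\cQ)$ has degree at most $d+1$,
and the coefficient of $k^{d+1}$ is non-negative. If it vanishes, the components
of $\Supp\cQ$ of dimension $m+d$ that dominate $T$ are products.
\item If $\cQ$ is vertical, then $\Lambda_s(\cQ)\ge0$, with equality only if
$q(\Supp\cQ)$ is negligible.
\item Let $\Supp\cQ\subset A\times T$, where $A=\bigcup A_i$ has pure dimension
$d$. Let $\Delta_i$ be a general small polydisc transversal to $A_i$, and let
$\cQ_{\Delta_i}$ be the direct image on $T$ of $\cQ|_{\Delta_i\times T}$. Then
\[ \Lambda_s(\cQ)=\frac{k^d}{d!}\sum_i\Big(\int_{A_i}\omega^d\Big)
\big(\deg\cQ_{\Delta_i}-s\rk\cQ_{\Delta_i}\big)+O(k^{d-1}).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from (E) and Lemma~\ref{l:erg}(2).

For (2), d\'evissage writes the class of $\cQ$ as a combination of derived direct
images from manifolds $X\times\tilde D$, where $\tilde D$ resolves an irreducible
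subset $D\subsetneq T$. By (F), only divisors contribute. We get
$\Lambda_s(\cQ)=\sum_D\deg(D)P_D$, where $D$ runs over the divisorial components
of $q(\Supp\cQ)$. Here $P_D>0$ is a sum of Hilbert polynomials of non-zero
sheaves, namely of general fibres over $D$ of the factors of a filtration of
$\cQ$.

In (3) both sides are additive. So it suffices to treat the derived direct image
of a sheaf $\tilde\cQ$ on $\tilde A\times T$, where $\tilde A$ resolves an
irreducible subset of $A$, of dimension $d'\le d$ say. By (F), we may compute
$\Lambda$ on $\tilde A$. It has degree at most $d'$, and the coefficient of
$k^{d'}/d'!$ is $\deg(\tilde\cQ|_{\{a\}\times T})\int_{\tilde A}\omega^{d'}$ for
general $a$.
\end{proof}

\begin{prop}\label{p:sub}
Let $V$ be semistable of slope $s$ on $T$, let $F$ be coherent on $X$, and let
$\cG\subset F\boxtimes V$. Then $\Lambda(\cG)\le sP(\cG)$. If equality holds and
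$t_0\in T$, the fibres $\cG_t$ are mutually isomorphic for very general $t$ near
$t_0$.
\end{prop}
\begin{proof}
\emph{The stable case.} Let $V$ be stable and $\cQ=(F\boxtimes V)/\cG$. We prove
that $\Lambda_s(\cQ)\ge0$, and that equality implies $\cG\subset F_0\boxtimes V$
for some $F_0\subset F$, with quotient supported over a negligible set. We use
induction on the dimension $d$ of the general fibre of $\cQ$. By
Lemma~\ref{l:RR}(2), we may assume that $\cQ$ is non-zero and has no vertical
subsheaf. Then $\dim\Supp\cQ=m+d$. By Lemma~\ref{l:RR}(1), we may assume that the
coefficient of $k^{d+1}$ vanishes and that the top-dimensional part of the
support is $A\times T$.

Choose $N$ such that $\cI_A^N\cQ$ has support of dimension less than $m+d$. This
sheaf contributes non-negatively to the coefficient of $k^d$, again by
Lemma~\ref{l:RR}(1). Put $\bar\cQ=\cQ/\cI_A^N\cQ$. For a transversal polydisc
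$\Delta$, the sheaf $\bar\cQ_\Delta$ is a quotient of $F_\Delta\otimes V$, where
$F_\Delta=H^0((F/\cI_A^NF)|_\Delta)$ is finite-dimensional. So
$\deg\bar\cQ_\Delta\ge s\rk\bar\cQ_\Delta$. By Lemma~\ref{l:RR}(3), the
coefficient of $k^d$ in $\Lambda_s(\cQ)$ is non-negative.

Suppose that it vanishes. Then for general $\Delta$, the kernel of
$F_\Delta\otimes V\to\bar\cQ_\Delta$ is a subobject in $\cC$. By
Lemma~\ref{l:frame}, it is generically of the form $F'_\Delta\otimes V$. Let
$\cG'\supset\cG$ be the kernel of the map from $F\boxtimes V$ to the maximal pure
quotient of $\cQ$ of dimension $m+d$. A subsheaf whose quotient is pure of
dimension $d$ and supported on $A$ is determined by its restrictions to the
general polydiscs $\Delta$, and likewise for $A\times T$. Hence a general fibre
$\cG'_t$ is invariant under $\End(V(t))$, so it has the form $F_0\otimes V(t)$.
For the same reason $\cG'=F_0\boxtimes V$. Now
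$\Lambda_s(\cQ)=\Lambda_s((F_0\boxtimes V)/\cG)$, and the induction hypothesis
applies.

\emph{The general case.} A Jordan--H\"older filtration of $V$ with stable factors
$V^i$ induces a filtration of $\cG$ with factors $\cG^i\subset F\boxtimes V^i$.
The inequality follows by additivity. If equality holds, then
$\cG^i=F_i\boxtimes V^i$ away from a negligible subset of $T$, for certain
$F_i\subset F$.

Let $y\in X$ and $N\ge1$. Modulo sheaves with negligible support, the image of
$\cG$ in $(F/\mathfrak m_y^NF)\otimes V$ is an iterated extension of quotients of
the sheaves $(F_i/\mathfrak m_y^NF_i)\otimes V^i$. So its degree is at least $s$
times its rank, and it is a subobject in $\cC$. It is therefore generically
constant in the frame of Lemma~\ref{l:frame}. Use this frame to view the $\cG_t$
as subsheaves of $F^{\oplus\rk V}$. By Krull's theorem, their stalks at $y$ agree
for very general $t$.

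The quotient $F^{\oplus\rk V}/\cG_t$ is an iterated extension of copies of the
$F/F_i$. So its associated subvarieties belong to a fixed finite list. Choose a
point $y$ on each of them. For very general $t$ and $t'$, the map
$\cG_{t'}\to F^{\oplus\rk V}/\cG_t$ vanishes near these points, hence everywhere.
By symmetry, $\cG_t=\cG_{t'}$.
\end{proof}

\subsection{The lower coefficients}

\begin{prop}\label{p:lower}
Let $T$ be compact, and assume (1) and (2) of Proposition~\ref{p:leading}. Then
$\ell(\nu)\ge0$. If $\ell(\nu)=0$, the classifying map $T\to M$ is constant.
\end{prop}
\begin{proof}
Choose $x\in X$ such that Lemma~\ref{l:rank} applies to $I$, and such that
$\{x\}\times T$ meets the singular loci of the $\cG_j$ in codimension at least
two. Let $(J,\xi)$ be given by that lemma. For every $t$ we have
\[ \dim\Hom(\cE_t,J)\le\sum_j\dim\Hom(F_j,J)\le\sum_j\rk F_j=r .\]
On a non-empty open set, $\xi_*:\Hom(\cE_t,J)\to\cE_t(x)^*$ is surjective. By
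semicontinuity, the spaces $\Hom(\cE_t,J)$ therefore form a vector bundle $V^*$
of rank $r$. Consider the evaluation map $\cE\to J\boxtimes V$.

If all $\cG_j$ are locally free at $(x,t)$, then $\xi_*$ is injective. Indeed, a
non-zero map killed by $\xi$ would induce a non-zero map $F_j\to J$ killed by
$\xi$, for some $j$. Extend $\xi$ to a map $J|_U\to\cO_U$ on a neighbourhood $U$
of $x$. The determinant of the composition $\cE|_{U\times T}\to\cO_U\boxtimes V$
has no zeros on $\{x\}\times T$ outside codimension two. So it has none on
$\{x\}\times T$, and by compactness none on $U\times T$ for small $U$. We conclude
that
\[ \cE\subset J\boxtimes V,\qquad
\cE^{**}|_{U\times T}\cong\cO_U\boxtimes V,\qquad \deg\cE=\deg V .\]

Let $0=V_0\subset\dots\subset V_l=V$ be the Harder--Narasimhan filtration, with
slopes $s_1>\dots>s_l$. Put $\cE^a=\cE\cap(J\boxtimes V_a)$. Over $U$, the
inclusion $\cO_U\boxtimes V\to J\boxtimes V$ is an element of
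$H^0(U,J)\otimes\End(V)$, and $\xi$ is a retraction of it. Endomorphisms of $V$
preserve the $V_a$. Hence $\rk\cE^a=\rk V_a$, and
$\deg\cE=\sum_as_a\rk(\cE^a/\cE^{a-1})$.

Apply Proposition~\ref{p:sub} to
$\cE^a/\cE^{a-1}\subset J\boxtimes(V_a/V_{a-1})$. Together with \eqref{e:ell} and
summation by parts, this gives
\[ \ell(\nu)\ge\deg(\cE)\,p-\sum_as_aP(\cE^a/\cE^{a-1})
=\sum_{a<l}(s_a-s_{a+1})\big(\rk(\cE^a)\,p-P(\cE^a)\big).\]
The right-hand side is non-negative because the fibres of $\cE$ are semistable.

Suppose $\ell(\nu)=0$. Then for general $t$ all $\cE^a_t$ have reduced polynomial
$p$, so $\cE_t$ is $S$-equivalent to $\bigoplus_a(\cE^a/\cE^{a-1})_t$. By the
equality case of Proposition~\ref{p:sub}, this sheaf is independent of $t$ on a
dense subset of a ball. Hence $T\to M$ is constant.
\end{proof}

\section{Properties of the moduli space}\label{s:properties}

\begin{thm}[Positivity]\label{t:pos}
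Every harmonic current $\nu\ne0$ on $M$ satisfies $\ell(\nu)>0$.
\end{thm}
\begin{proof}
We work in a second countable neighbourhood of $\Supp\nu$. Positivity for
$k\gg0$ is a lexicographic condition on the coefficients, so it is preserved
under integration. We may therefore assume that $\nu$ is extremal. By
Proposition~\ref{p:cover} and Lemma~\ref{l:lift}, $\nu$ is the image of a generic
current on a manifold $T$ that carries a family inducing the map $T\to M$. By
Proposition~\ref{p:leading}, $\lambda_{n-1}\cdot\nu\ge0$. We are done unless
equality holds.

In that case, let $I$ be as in Proposition~\ref{p:leading}(2). By (B), the
subsheaves of $I$ with Chern character $\tau$ are parametrised by a compact
space. Resolve those components that meet the semistable locus, and apply (C).
This yields a compact analytic subset $M'\subset M$ that contains the classes of
all semistable subsheaves of $I$ with Chern character $\tau$. A non-empty open
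subset of $T$ maps into $M'$, hence so does all of $T$. Thus $\nu$ is carried by
$M'$.

Now repeat the construction over $M'$. The new manifold $T$ is proper over $M'$,
hence compact. Propositions~\ref{p:leading} and~\ref{p:lower} give
$\ell(\nu)\ge0$. Equality would make $T\to M$ constant and force $\nu=0$.
\end{proof}

\begin{proof}[Proof of the main theorem]
Part (1) is Theorem~\ref{t:existence}.

(2) Let $C\subset\R^n$ be the set of vectors $(\lambda_j\cdot\nu)_{0\le j<n}$,
where $\nu$ runs over the harmonic currents of mass one supported over
$\overline U$. It is compact. Put $C_j=\{c\in C\mid c_i=0\text{ for all }i>j\}$.
By Theorem~\ref{t:pos}, we have $c_0>0$ on $C_0$, and $c_j>0$ on
$C_j\setminus C_{j-1}$ for $j\geq1$.

Suppose that $c_0+a_1c_1+\dots+a_{j-1}c_{j-1}$ is positive on $C_{j-1}$. Then it
is positive on an open neighbourhood of $C_{j-1}$ in $C_j$. On the complement of
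this neighbourhood, $c_j$ has a positive lower bound. So adding $a_jc_j$ with
$a_j$ large gives a function that is positive on $C_j$. By induction we reach
$C_{n-1}=C$, and Lemma~\ref{l:HB} applies.

(3) By definition \cite{To21}, a bounded set consists of fibres of one coherent
sheaf over a compact subset of a complex space. Stratify this space by flatness
and resolve the closures of the finitely many relevant strata. Then (C) shows
that $M$ is a finite union of continuous images of compact sets. So $M$ is
compact, and (2) applies with $U=M$. Boundedness holds for projective $X$ by
\cite[Prop.~6.3]{GT17}, and for surfaces by \cite[Thm.~1.4]{Zh}.
\end{proof}

\end{document}
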